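# Finite time blowup for the modified intermediate long wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The modified intermediate long wave equation is the finite depth version of the mass critical modified Benjamin–Ono equation. Its solutions stay bounded in the energy space when their mass is below that of the Benjamin–Ono ground state $Q$. Blowup was expected from this level on, but no blowup solution was known at any finite depth.

For every depth, we construct smooth solutions that blow up in finite time and have exactly the mass of $Q$, with any given positive energy. More generally, any smooth compactly supported function can be prescribed as the blowup residue. Thus blowup occurs at mass $m$ if and only if $m\ge\|Q\|_{L^2}^2$.

We also show that suitable residues force concentration at the scale $t^\nu|\log t|^\gamma$, for any $1\le\nu<\frac65$ and $\gamma\in\mathbb R$. All the results hold at infinite depth as well.

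## 1. Introduction

### 1.1. Problem setting

We study real solutions on the line of the focusing modified intermediate long wave equation (mILW)
$$\partial_tu+\partial_x(u^3-\mathcal Mu)=0,\qquad \widehat{\mathcal Mf}(\xi)=\xi\coth(\delta\xi)\,\hat f(\xi).\tag{1.1}$$
The parameter $\delta>0$ is the depth. The symbol is often written $\xi\coth(\delta\xi)-1/\delta$, which amounts to a change of frame. We also allow $\delta=\infty$. Then $\mathcal M=D:=|\partial_x|$, and (1.1) is the modified Benjamin–Ono equation (mBO).

The mass $\|u\|_{L^2}^2$ and the energy
$$E(u)=\frac12(\mathcal Mu,u)-\frac14\int u^4$$
are conserved. If $u(t,x)$ is a solution, so is $u(-t,-x)$. By the classical energy method (see [ABFS]), the Cauchy problem is locally well-posed in $H^k$ for $k\ge2$, and a solution persists in $H^k$ as long as it is bounded in $H^2$. For the energy space $H^{1/2}$, see [KT] when $\delta=\infty$ and [GW] for finite depth and small mass.

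Let $Q$ be the positive even ground state of $DQ+Q=Q^3$, which is unique by [FL]. It is an optimizer of the inequality [We]
$$\int f^4\le 2\,\frac{\|f\|_{L^2}^2}{\|Q\|_{L^2}^2}\,\|D^{1/2}f\|_{L^2}^2 .$$
The operator $R:=\mathcal M-D$ is nonnegative, so
$$E(u)\ge\frac12\Big(1-\frac{\|u\|_{L^2}^2}{\|Q\|_{L^2}^2}\Big)\|D^{1/2}u\|_{L^2}^2+\frac12(Ru,u).\tag{1.2}$$
In particular, solutions of mass less than $\|Q\|_{L^2}^2$ are bounded in $H^{1/2}$.

For $\delta=\infty$, Martel and Pilod [MP1] proved that this threshold is sharp. They constructed an $H^{1/2}$ solution with the mass of $Q$ that concentrates at the scale $\lambda(t)\sim t$ as $t\downarrow0$. For finite depth there is no scaling symmetry, and Saut's survey [Sa] records the corresponding result as expected but not known. We settle this question here.

### 1.2. Main results

We place the blowup at $t=0$ and approach it from positive times. Set $m_0=\int Q$. Our solutions satisfy
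$$u(t)-\frac1{\lambda^{1/2}(t)}Q\Big(\frac{\cdot-\sigma(t)}{\lambda(t)}\Big)\longrightarrow\Theta\quad\text{in }H^{1/2}\text{ as }t\downarrow0,\tag{1.3}$$
with $\lambda(t)\to0$. Hence $\|D^{1/2}u(t)\|_{L^2}\sim\lambda^{-1/2}(t)\|D^{1/2}Q\|_{L^2}$. We call $\Theta$ the residue.

**Theorem 1.1.** *Let $\delta\in(0,\infty]$, $E_0>0$ and $\Theta\in C_c^\infty(\mathbb R)$. There is a solution $u\in C((0,T_0],H^\infty)$ of (1.1), for some $T_0>0$, which satisfies (1.3) with*
$$\lambda(t)\sim\frac{8E_0}{m_0^2}\,t,\qquad \sigma(t)\sim\frac{m_0^2}{8E_0}\log t .$$
*Moreover, $\|u\|_{L^2}^2=\|Q\|_{L^2}^2+\|\Theta\|_{L^2}^2$ and $E(u)=E_0+E(\Theta)$.*

Together with (1.2), this determines the masses at which blowup occurs.

**Corollary 1.2.** *For every $\delta\in(0,\infty]$, equation (1.1) has an $H^\infty$ solution of mass $m$ whose $H^{1/2}$ norm blows up in finite time if and only if $m\ge\|Q\|_{L^2}^2$.*

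At finite depth, (1.2) shows that every function of mass $\|Q\|_{L^2}^2$ has positive energy. So Theorem 1.1 with $\Theta=0$ gives minimal mass blowup at every possible energy.

**Theorem 1.3.** *Let $\delta\in(0,\infty]$, $\nu\in[1,\frac65)$, $\gamma\in\mathbb R$ and $m>\|Q\|_{L^2}^2$. There exist $\Theta\in H^\infty$ and a solution $u\in C((0,T_0],H^\infty)$ of (1.1), of mass $m$, which satisfies (1.3) with*
$$\lambda(t)\sim t^\nu|\log t|^\gamma .$$
*If $\nu=1$ and $\gamma>1$, then $\sigma(t)\to0$, so that blowup occurs at a finite point. Otherwise $\sigma(t)\to-\infty$.*

For $\delta=\infty$ and $\Theta=0$, Theorem 1.1 is the existence result of [MP1], with additional smoothness. We have not found the other cases of either theorem in the literature, even for mBO.

### 1.3. Open problems

1. Which other exponents $\nu$ occur? The bound $\nu<\frac65$ comes from our estimates, and we do not expect it to be optimal.
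2. At finite depth, is the minimal mass blowup solution of given energy unique up to symmetries?
3. Does mILW have a stable blowup regime? Our construction gives no stability.

### 1.4. Sketch of the proof

We use the position $\sigma$ of the bubble as the time variable, with $dt=\lambda\,d\sigma$. A bubble whose scale varies leaves a wake behind it. Computing the energy of the bubble, the wake and the residue gives the law
$$\frac{m_0^2}4\frac{d\zeta}{d\sigma}=E_0\zeta+\frac{m_0}2\Theta(\sigma),\qquad\zeta=\lambda^{1/2}.$$
Section 2 chooses $\Theta$ and $E_0$ so that the desired scale solves this equation.

In Section 3 we construct an approximate solution whose error is smaller than any power of $\lambda$. Each correction requires an integration in $\sigma$ at fixed $x$ and an inversion of the linearized operator. We measure errors in $L^1$, and only use derivatives along the path of the bubble and at its scale. This avoids expanding the algebraic tails, which limited the accuracy of the profile in [MP1].

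With such an error, an energy estimate may lose any fixed power of $\lambda$. We prove such an estimate in Sections 4 and 5. It needs no virial coercivity and no localization of $D$. Section 6 concludes by compactness.

### 1.5. Related results

Blowup near the soliton is well understood for the critical generalized KdV equation (gKdV) [MM, MMR1, MMR2]. For nonlocal models, see [KMR], the numerical study [RWY], and the results [KLR, Pa] on the half-wave equation.

Several techniques used below come from earlier work.

- Forcing the scale by a prescribed tail or residue was done for gKdV in [MMR3, MP2, MP3], and for the wave equation in [Je].
- The construction from the blowup time by compactness goes back to [Me, RS].
- Approximate solutions of arbitrary order appear in [KST] and, for gKdV, in [CM].
- Our orthogonality conditions and the functional $J$ of Section 4 are adapted from [MM].
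- The correction in Section 5.2 is a modified energy, as in [Kw].

### 1.6. Notation and the linearized operator

We write $a\approx b$ if $a\lesssim b\lesssim a$, and $a\sim b$ if $a/b\to1$. The letter $\eta$ denotes an arbitrarily small positive number, on which implicit constants may depend. The gradient of the energy is $E'(u)=\mathcal Mu-u^3$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

For finite $\delta$, the symbol of $R$ is $2|\xi|/(e^{2\delta|\xi|}-1)$. Its products with powers of $\xi$ belong to $H^1$. Hence $R$ is the convolution with a kernel $K$ whose derivatives of all orders are integrable. For $\delta=\infty$, $K=0$.

Let $\mathcal Y_j$ be the set of smooth functions $P$ with $|P^{(k)}(y)|\lesssim\langle y\rangle^{-j-k}$ for all $k$. Set
$$\Lambda=\tfrac12+y\partial_y,\qquad L=D+1-3Q^2,\qquad\psi=y\Lambda Q,\qquad\rho(y)=\int_y^\infty\Lambda Q .$$
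The following facts come from [We, FL, KMR] and are collected in [MP1, Section 2.1].

**Lemma 1.4.** *One has $Q\in\mathcal Y_2$ and $\|D^{1/2}Q\|_{L^2}^2=\frac12\int Q^4$. The operator $L$ is self-adjoint with domain $H^1$, essential spectrum $[1,\infty)$ and kernel $\mathbb RQ'$. Moreover $L\Lambda Q=-Q$, $(Q,\Lambda Q)=0$, and for some $c>0$,*
$$(Lf,f)\ge c\|f\|_{H^{1/2}}^2-c^{-1}\big[(f,Q)^2+(f,\Lambda Q)^2+(f,Q')^2\big].$$

Integration by parts and parity give
$$\int\Lambda Q=-\frac{m_0}2,\quad(\Lambda Q,\rho)=\frac{m_0^2}8,\quad(\Lambda Q,\psi)=0,\quad(Q',\psi)=\|\Lambda Q\|_{L^2}^2 .$$
Suppose that $\varepsilon\perp\Lambda Q,\psi$, and write $\varepsilon=f+aQ'$ with $f\perp Q'$. Then $|a|\lesssim\|f\|_{L^2}$, and Lemma 1.4 applied to $f$ gives
$$(L\varepsilon,\varepsilon)\ge c_0\|\varepsilon\|_{H^{1/2}}^2-C(\varepsilon,Q)^2\tag{1.4}$$
for some $c_0>0$.

## 2. The reference scale and the residue

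### 2.1. Choice of the data

Let $h(t)=8E_0t/m_0^2$ for Theorem 1.1. For Theorem 1.3, let $h(t)=t^\nu|\log t|^\gamma$ and $E_0=0$. In the first case we put $\nu=1$. Set
$$\kappa=\frac{\nu-1}\nu\in\Big[0,\frac16\Big).$$
Let $\sigma$ be a primitive of $1/h$, and let $\sigma_-$ be its limit at $t=0$. This limit is finite exactly when $\nu=1$ and $\gamma>1$, and we then take $\sigma_-=0$.

From now on $h$ is a function of $\sigma$, considered near $\sigma_-$. Primes on functions of $\sigma$ denote $d/d\sigma$. Let $\ell=h/h'$. Since $\ell\,\partial_\sigma=(\nu+\gamma/\log t)^{-1}t\partial_t$, with $\gamma=0$ in the first case, we have
$$|h^{(j)}|\lesssim h\ell^{-j},\qquad|\ell^{(j)}|\lesssim\ell^{1-j},\qquad\ell'\to-\kappa .$$
Using $d\log\ell/d\log h=\ell'$ and $d\sigma=\ell\,dh/h$, we obtain
$$h^{-\kappa+\eta}\lesssim\ell\lesssim h^{-\kappa-\eta},\qquad\int_{\sigma_-}^\sigma h^a\lesssim h^{a-\kappa-\eta}\quad(a>\kappa).\tag{2.1}$$
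Also, $h(x)\approx h(\sigma)$ and $\ell(x)\approx\ell(\sigma)$ for $|x-\sigma|\le\ell(\sigma)$. The functions $h^{1/2}/\ell$ and $h^{1/2}/\ell^2$ are increasing.

Set $\zeta_0=h^{1/2}$ and
$$\Delta(\zeta)=\frac{m_0^2}4\zeta'-E_0\zeta-\frac{m_0}2\Theta(\sigma).$$
We require that $\Theta$ and all its derivatives be integrable, and that
$$\Delta(\zeta_0)=0\quad\text{near }\sigma_- .\tag{2.2}$$
In Theorem 1.1 this holds for every $\Theta\in C_c^\infty$, because $\zeta_0'=4E_0\zeta_0/m_0^2$.

For Theorem 1.3, take $\frac{m_0}2\zeta_0'$, cut off close to $\sigma_-$ and extended by zero. By (2.1), its derivatives are integrable and its $L^2$ norm is as small as we wish. Adding a bump function further to the right, we obtain $\Theta$ satisfying (2.2) and $\|\Theta\|_{L^2}^2=m-\|Q\|_{L^2}^2$.

In both cases,
$$|\Theta(x)|+\ell|\Theta'(x)|\lesssim h^{1/2}/\ell\qquad\text{for }|x-\sigma|\le\ell .\tag{2.3}$$

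### 2.2. Function classes

The functions below are smooth and are defined for $\sigma$ near $\sigma_-$, on an interval that may shrink at each step. They may depend on a parameter $\theta\in[0,1]$, which only serves to compare two choices of scale.

Fix $d\ge0$ and let $Y=\partial_\sigma+\partial_x$. We say that

- $f(\sigma)\in\mathcal O^a$ if $|\partial_\sigma^i\partial_\theta^jf|\lesssim h^{a+jd-\eta}$,
- $f(\sigma,x)\in\mathcal B^a$ if $\|Y^i\partial_\theta^j\partial_x^kf\|_{L^1}\lesssim h^{a+jd-k-\eta}$,

for all $i,j,k\ge0$ and all $\eta>0$. We also set
$$\mathcal A^a=\{f:\ f,\partial_xf\in\mathcal B^a\},\qquad\mathcal S^a=\{f:\ \partial_x^kf\in\mathcal B^a\text{ for all }k\}.$$
In a formula, the name of a class stands for one of its elements. Note that $\Theta\in\mathcal S^0$, while $\Theta(\sigma)\in\mathcal O^{1/2}$ by (2.2).

A function $\zeta(\sigma)$ is *admissible* if $\zeta-\zeta_0\in\mathcal O^{1-2\kappa}$. We also allow segments $\zeta=(1-\theta)\zeta^\flat+\theta\zeta^\sharp$, where $\zeta^\flat,\zeta^\sharp$ are admissible and $\zeta^\sharp-\zeta^\flat\in\mathcal O^{1/2+d}$. In all cases $\zeta\sim\zeta_0$ and $\zeta^{\pm1}\in\mathcal O^{\pm1/2}$. Given $\zeta$, we set
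$$\lambda=\zeta^2,\qquad y=\frac{x-\sigma}\lambda,\qquad Q_\lambda=\lambda^{-1/2}Q(y).$$
Observe that
$$Yy=-\frac{\lambda'}\lambda y,\qquad\partial_\theta y=-\frac{\partial_\theta\lambda}\lambda y .\tag{2.4}$$

**Lemma 2.1.**

*(i) One has $\mathcal S^a\subset\mathcal A^a\subset\mathcal B^a\subset\mathcal A^{a-1}$, $\mathcal A^a\mathcal A^{a'}\subset\mathcal A^{a+a'}$ and $\mathcal A^a\mathcal B^{a'}\subset\mathcal B^{a+a'}$. If $f\in\mathcal A^a$, then $\|f\|_{L^\infty}\lesssim h^{a-\eta}$. If $f\in\mathcal B^a$, then $\int f\,dx\in\mathcal O^a$ and $\|f\|_{L^2}\lesssim h^{a-1/2-\eta}$.*

*(ii) One has $D\mathcal A^a\subset\mathcal B^a$, $D\mathcal S^a\subset\mathcal S^a$ and $R\mathcal B^a\subset\mathcal S^a$.*

*(iii) Let $\phi\in\mathcal S^a$. Then $\phi\rho(y)\in\mathcal A^a$. If $P\in\mathcal Y_1$, then $\phi P(y)\in\mathcal B^{a+1}$. If $P\in\mathcal Y_2$, then $P(y)\in\mathcal B^1$ and $(\phi-\phi|_{x=\sigma})P(y)\in\mathcal B^{a+2}$.*

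*Proof.* Part (i) follows from the Leibniz rule and $\|f\|_{L^\infty}\le\|\partial_xf\|_{L^1}$.

For (ii), the operators $D$ and $R$ commute with $Y,\partial_\theta,\partial_x$. We split the integral
$$Df(x)=\frac1\pi\int_0^\infty\frac{2f(x)-f(x+r)-f(x-r)}{r^2}\,dr$$
at $r=h$ and $r=1$. This gives
$$\|Df\|_{L^1}\lesssim h\|f''\|_{L^1}+|\log h|\,\|f'\|_{L^1}+\|f\|_{L^1}.$$
For $R$, use $K^{(k)}\in L^1$. The same formula for $D$ gives, for later use,
$$\|Df\|_{L^\infty}\lesssim\|f\|_{L^\infty}+\|f''\|_{L^\infty}.\tag{2.5}$$

For (iii), the spaces $\mathcal Y_j$ are stable under $\partial_y$ and $y\partial_y$, while $\rho$ is bounded and $\rho'\in\mathcal Y_2$. Also, $Y$ commutes with restriction to $x=\sigma$. By (2.4), the claims reduce to $\int\langle y\rangle^{-2}dx\lesssim h$ and
$$\int|\phi|\langle y\rangle^{-1}dx\lesssim h|\log h|\,\|\phi\|_{L^\infty}+h\|\phi\|_{L^1},\qquad\int\min(1,|x-\sigma|)\langle y\rangle^{-2}dx\lesssim h^2|\log h| .\qquad\square$$

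### 2.3. Two inversion lemmas

**Lemma 2.2.** *If $a>\kappa$ and $f\in\mathcal B^a$, then $\mathcal Tf(\sigma,x):=\int_{\sigma_-}^\sigma f(\sigma',x)\,d\sigma'$ belongs to $\mathcal A^{a-\kappa}$.*

*Proof.* Write $g=\mathcal Tf=\int_0^\infty f(\sigma-r,x)\,dr$, where $f$ is extended by zero if $\sigma_-$ is finite. Then $Y$ and $\partial_\theta$ commute with $\mathcal T$, and (2.1) gives
$$\|Y^i\partial_\theta^jg\|_{L^1}\lesssim h^{a-\kappa+jd-\eta}.$$
Since $\partial_\sigma g=f$, we have $\partial_xg=Yg-f$. By induction,
$$\partial_x^kg=Y^kg-\sum_{l<k}Y^{k-1-l}\partial_x^lf .$$
Thus $k\ge1$ derivatives in $x$ cost at most a factor $h^{1-k}$. $\square$

Let $\Pi$ be the orthogonal projection onto $\mathbb RQ'$. By Lemma 1.4, $G=(L+\Pi)^{-1}$ is bounded from $L^2$ to $H^1$. We denote by $L_\lambda,\Pi_\lambda,G_\lambda$ these operators acting in the variable $y$. Thus $L_\lambda=1+\lambda D-3Q^2(y)$ in the variable $x$.

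**Lemma 2.3.**

*(i) The operator $G$ and its iterated commutators with $\partial_y$ and $y\partial_y$ are bounded for the $L^1$ and $L^\infty$ norms.*

*(ii) Let $g\in\mathcal A^a$ and $w=G_\lambda g$. Then $w\in\mathcal A^a$, and for some $\mu\in\mathcal O^a$,*
$$L_\lambda w=g-\mu Q'(y),\qquad(Y-\partial_xL_\lambda)w=\partial_\sigma g+\mu\lambda^{-1}Q''(y)+\mathcal B^{a+1}.$$

*Proof.* (i) Let $S=3Q^2-\Pi$, so that
$$G=(1+D)^{-1}+GS(1+D)^{-1}.$$
The operator $(1+D)^{-1}=\int_0^\infty e^{-r}e^{-rD}dr$ is bounded on $L^\infty$. Moreover $S:L^\infty\to L^2$ and $G:L^2\to L^\infty$. So $G$ is bounded on $L^\infty$, and on $L^1$ by symmetry. Hence so is $DG=1-G+SG$.

We have $[\partial_y,D]=0$ and $[y\partial_y,D]=-D$. The iterated commutators of $S$ are multiplications by functions in $\mathcal Y_2$, plus finite rank operators with kernels in $\mathcal Y_2\otimes\mathcal Y_2$. We conclude by iterating $[X,G]=-G[X,L+\Pi]G$.

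(ii) By (i) and (2.4), $G_\lambda$ preserves each class $\mathcal B^a$. By Lemma 2.1, $\Pi_\lambda g=\mu Q'(y)$ with $\mu\in\mathcal O^a$, and
$$w-g=G_\lambda\big(3Q^2(y)g-\lambda Dg-\Pi_\lambda g\big)\in\mathcal B^{a+1}\subset\mathcal A^a .$$
Since $\Pi L=0$, we have $\Pi_\lambda w=\Pi_\lambda g$, which gives the first identity. The second one follows from $Yw-\partial_xg=\partial_\sigma g+Y(w-g)$. $\square$

## 3. The blowup profile

With $dt=\lambda\,d\sigma$, equation (1.1) becomes $\mathcal P(u)=0$, where
$$\mathcal P(U)=\partial_\sigma U-\lambda\partial_xE'(U).$$
We call $U=Q_\lambda+V$ a *profile* if $V-\Theta\in\mathcal A^{1/2-\kappa}$. For a profile, we define the following rescaled objects, viewed in the variable $y$:
$$W=\lambda^{1/2}U=Q+\widetilde V,\qquad\Gamma=\lambda^{3/2}E'(U)=-Q+\Xi,\qquad\mathcal L=1+\lambda(\mathcal M-3U^2).$$

**Proposition 3.1.** *There exist an admissible $\zeta$ and a profile $U$ with the following properties.*

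*(i) The function $\beta:=\lambda'$ satisfies $\beta\approx h/\ell$ and $|\lambda\beta'|\lesssim\beta^2$.*

*(ii) For all $k$ and $N$, $\ \|\mathcal P(U)\|_{H^k}+|E(U)-E(\Theta)-E_0|\lesssim h^N$.*

*(iii) Let $\omega=\min(1,\beta\langle y\rangle)$ and $\|f\|_*=\|f\|_{L^2(dy)}+\beta^{-1/2}\|f\|_{L^\infty}$. Then*
$$|\widetilde V|\lesssim\min(\omega,\lambda^{1/2}),\qquad|\lambda Y\widetilde V|\lesssim\beta\omega,\tag{3.1}$$
$$\|\Xi\|_*\lesssim\beta^{1/2},\qquad\|\lambda Y\Xi\|_*\lesssim\beta^{3/2},\tag{3.2}$$
$$\|(\mathcal L-L)P\|_*\lesssim\beta^{1/2}\quad\text{for each }P\in\mathcal Y_2 .\tag{3.3}$$

The rest of this section proves the proposition.

### 3.1. Corrections for a given scale

Let $\zeta$ be admissible, or a segment. The equation of $Q$ gives
$$\mathcal P(U)=-2\zeta'\lambda^{-1}\Lambda Q(y)+(Y-\partial_xL_\lambda)V+\lambda\partial_x(3Q_\lambda V^2+V^3-RU).\tag{3.4}$$
By Lemma 2.1(iii), $Q_\lambda\in\mathcal B^{1/2}$. Writing $\Theta=\Theta(\sigma)+(\Theta-\Theta(\sigma))$, we also get $Q_\lambda\Theta\in\mathcal B^1$. Hence every profile satisfies
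$$Q_\lambda V\in\mathcal B^{1-\kappa},\qquad Q_\lambda V^2=(Q_\lambda\Theta)V+(Q_\lambda V)(V-\Theta)\in\mathcal A^0,\qquad E'(U)=-\lambda^{-1}Q_\lambda+\mathcal B^0 .\tag{3.5}$$
In particular, the last term of (3.4) is in $\mathcal B^1$. For $w\in\mathcal A^a$ with $a\ge\frac12-\kappa$, (3.4) and (3.5) give
$$\mathcal P(U+w)-\mathcal P(U)=(Y-\partial_xL_\lambda)w+\mathcal B^{a+1-\kappa},\qquad E(U+w)-E(U)\in\mathcal O^{a-1/2}.\tag{3.6}$$

The first correction contains the wake. Extend $\zeta'$ by zero to the left of $\sigma_-$, and set
$$\phi=2\zeta'(x)\,\chi\Big(\frac{x-\sigma}\ell\Big),\qquad V_0=G_\lambda\big(\phi\rho(y)+3\Theta(\sigma)Q^2(y)\big).$$
By (2.1), $\phi\in\mathcal S^{1/2-\kappa}$, so $V_0\in\mathcal A^{1/2-\kappa}$.

**Lemma 3.2.** *There are profiles $U_n=Q_\lambda+\Theta+V_0+\dots+V_n$, $n\ge0$, such that*
$$\mathcal P(U_n)=f_n+\mu_n\lambda^{-1}Q''(y),\qquad f_n\in\mathcal B^{1+n(1-2\kappa)},\qquad V_{n+1}\in\mathcal A^{1-\kappa+n(1-2\kappa)},$$
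*with $\mu_n\in\mathcal O^{1/2-\kappa}$. Moreover,*
$$\zeta\big(E(U_n)-E(\Theta)-E_0\big)=\Delta(\zeta)+r_n[\zeta],\tag{3.7}$$
*where $r_n[\zeta]\in\mathcal O^{1-\kappa}$ and $r_{n+1}[\zeta]-r_n[\zeta]\in\mathcal O^{1-\kappa+n(1-2\kappa)}$.*

*Proof.* We compute
$$\partial_\sigma(\phi\rho(y))=\phi\lambda^{-1}\Lambda Q(y)+\frac{\lambda'}\lambda\phi\,\psi(y)+(\partial_\sigma\phi)\rho(y).$$
Here $\phi|_{x=\sigma}=2\zeta'$ and $\psi\in\mathcal Y_1$. The function $\partial_\sigma\phi$ is supported in $y>0$, where $\rho$ agrees with an element of $\mathcal Y_1$. So Lemma 2.1(iii) gives
$$\partial_\sigma(\phi\rho(y))=2\zeta'\lambda^{-1}\Lambda Q(y)+\mathcal B^{3/2-\kappa}.$$
By the same lemma,
$$L_\lambda\Theta=\Theta-3\Theta(\sigma)Q^2(y)+\mathcal A^1 .\tag{3.8}$$
Now Lemma 2.3 and $Y(\Theta(\sigma)Q^2(y))\in\mathcal B^{3/2}$ yield
$$(Y-\partial_xL_\lambda)(\Theta+V_0)=2\zeta'\lambda^{-1}\Lambda Q(y)+\mu_0\lambda^{-1}Q''(y)+\mathcal B^1 .$$
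By (3.4), this is the claim on $\mathcal P(U_0)$.

Given $f_n\in\mathcal B^a$ with $a\ge1$, define $V_{n+1}=-G_\lambda\mathcal Tf_n\in\mathcal A^{a-\kappa}$. By Lemmas 2.2, 2.3 and (3.6), this cancels $f_n$, changes $\mu_n$, and leaves an error $f_{n+1}\in\mathcal B^{a+1-2\kappa}$.

For the energy, write $U_n=Q_\lambda+V$ and expand:
$$E(U_n)=E(V)-\lambda^{-1}(Q_\lambda,V)+\frac12(RQ_\lambda,Q_\lambda+2V)-\frac32\int Q_\lambda^2V^2-\int Q_\lambda V^3 .$$
The last three terms and $E(V)-E(\Theta)$ belong to $\mathcal O^{1/2-\kappa}$. By (3.8) and Lemma 2.3, for some function $\mu(\sigma)$,
$$L_\lambda V=\Theta+\phi\rho(y)-\mu Q'(y)+\mathcal A^{1-\kappa}.$$
Using $L\Lambda Q=-Q$, $(\Lambda Q,Q')=0$ and Lemma 2.1(iii), we find
$$-\lambda^{-1}(Q_\lambda,V)=\lambda^{-3/2}(\Lambda Q(y),L_\lambda V)=\zeta^{-1}\Big(\Theta(\sigma)\int\Lambda Q+2\zeta'(\Lambda Q,\rho)\Big)+\mathcal O^{1/2-\kappa}.$$
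This proves (3.7). The estimate of $r_{n+1}-r_n$ follows from (3.6). $\square$

Apply Lemma 3.2 to a segment and integrate $\partial_\theta r_n$ over $[0,1]$. For admissible $\zeta^\flat,\zeta^\sharp$, we obtain
$$\zeta^\sharp-\zeta^\flat\in\mathcal O^{1/2+d}\quad\Longrightarrow\quad r_n[\zeta^\sharp]-r_n[\zeta^\flat]\in\mathcal O^{1-\kappa+d}.\tag{3.9}$$
The parameter $\theta$ will not be used again.

### 3.2. Choice of the scale

For $r\in\mathcal O^a$ with $a>\frac12$, let
$$\mathcal Ir=-\frac4{m_0^2}\int_{\sigma_-}^\sigma e^{4E_0(\sigma-\sigma')/m_0^2}\,r(\sigma')\,d\sigma' .$$
If $E_0>0$, then $\kappa=0$ and the exponential equals $\zeta_0(\sigma)/\zeta_0(\sigma')$. In both cases, (2.1) and (2.2) give
$$\mathcal Ir\in\mathcal O^{a-\kappa},\qquad(\mathcal Ir)'\in\mathcal O^a,\qquad\Delta(\zeta_0+\mathcal Ir)=-r .$$
Define $\zeta_{n+1}=\zeta_0+\mathcal I\,r_{n+1}[\zeta_n]$, and let $d_0=\frac12-2\kappa>0$. Each $\zeta_n$ is admissible. Lemma 3.2 and (3.9) show by induction that
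$$\zeta_{n+1}-\zeta_n\in\mathcal O^{1/2+(n+1)d_0}.$$

We sum these differences by Borel's procedure: we multiply the $n$-th term by $\chi(h/\epsilon_n)$, with $\epsilon_n\to0$ fast enough. These cutoffs are bounded in $\mathcal O^0$. We get an admissible $\zeta$ such that $\zeta-\zeta_n\in\mathcal O^{1/2+(n+1)d_0}$ for all $n$.

Fix this $\zeta$, and let $U_n$ be the corresponding profiles. Since $\Delta(\zeta_{n+1})=-r_{n+1}[\zeta_n]$, (3.7) and (3.9) give
$$E(U_{n+1})-E(\Theta)-E_0\in\mathcal O^{(n+1)d_0}.\tag{3.10}$$

This also makes $\mu_n$ small. Indeed, $\frac d{d\sigma}E(U_n)=(\mathcal P(U_n),E'(U_n))$. By (3.5), $E'(U_n)\in\mathcal A^{-3/2}$ and
$$(\lambda^{-1}Q''(y),E'(U_n))\sim\lambda^{-3/2}\|Q'\|_{L^2}^2 .$$
Together with (3.10) and the bound on $f_n$, this gives $|\mu_n|\lesssim h^{nd_0}$.

Finally, sum the $V_n$ by the same procedure. We get a profile $U$ with $U-U_n\in\mathcal A^{1-\kappa+n(1-2\kappa)}$ for all $n$. By (3.6), it satisfies Proposition 3.1(ii).

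### 3.3. Sharp estimates

The classes allow a loss $h^{-\eta}$, which we now remove from the leading terms. Since $\kappa<\frac16$, (2.1) gives
$$h^{1-\kappa-\eta}=o(h^{1/2}\ell^{-2}).\tag{3.11}$$
We have $(\zeta_1-\zeta_0)'\in\mathcal O^{1-\kappa}$ and $\zeta-\zeta_1\in\mathcal O^{3/2-4\kappa}\subset\mathcal O^{1-\kappa}$. Therefore
$$\zeta'\sim\zeta_0'=\frac{h^{1/2}}{2\ell},\qquad|\zeta''|\lesssim\frac{h^{1/2}}{\ell^2}.$$
This proves (i). In particular, $h^{1+\kappa+\eta}\lesssim\beta\lesssim h^{1+\kappa-\eta}$.

By the monotonicity of $h^{1/2}/\ell$ and $h^{1/2}/\ell^2$, we have $|\phi|+\ell|Y\phi|\lesssim h^{1/2}/\ell$. Terms in which $\lambda\partial_x$ falls on $\phi$ or $Y\phi$ are $O(h^{3/2-\kappa-\eta})$, hence smaller. We now use (2.3), (2.4) with $\lambda'/\lambda\approx1/\ell$, and Lemma 2.3(i) in $L^\infty$. They give
$$\sum_{j\le2}\Big(\|(\lambda\partial_x)^jf\|_{L^\infty}+\ell\,\|(\lambda\partial_x)^jYf\|_{L^\infty}\Big)\lesssim\frac{h^{1/2}}\ell\tag{3.12}$$
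for $f=V_0$. Since $V-\Theta-V_0\in\mathcal A^{1-\kappa}$, (3.11) extends this bound to $f=V-\Theta$.

*Proof of (3.1).* By (3.12), the part $\lambda^{1/2}(V-\Theta)$ of $\widetilde V$ is $O(\beta)$, and its image under $\lambda Y$ is $O(\beta^2)$. By (2.3), the same holds for $\lambda^{1/2}\Theta$ when $|x-\sigma|\le\ell$. Elsewhere $\omega\approx1$, $|\lambda^{1/2}\Theta|\lesssim\lambda^{1/2}$, and $|\lambda Y(\lambda^{1/2}\Theta)|\lesssim\beta+\lambda^{3/2}\lesssim\beta$.

*Proof of (3.2).* Write
$$\Xi=\lambda^{3/2}(RU+D\Theta-V^3)+\lambda^{3/2}D(V-\Theta)-3Q\widetilde VW .$$
The first term is in $\mathcal A^{3/2}$, and the other two are in $\mathcal B^{2-\kappa}$ by (3.5). By Lemma 2.1(i),
$$\|\Xi\|_{L^2(dy)}\lesssim h^{1-\kappa-\eta}\lesssim\beta^{1/2},\qquad\|\lambda Y\Xi\|_{L^2(dy)}\lesssim h^{2-\kappa-\eta}\lesssim\beta^{3/2}.$$
In $L^\infty$, the first term and its image under $\lambda Y$ are bounded by $h^{3/2-\eta}\lesssim\beta$ and $h^{5/2-\eta}\lesssim\beta^2$. The second term obeys the same bounds $\beta$ and $\beta^2$, by (2.5) in the variable $y$ and (3.12). So does the third, by (3.1) and $\langle y\rangle^{-2}\omega\le\beta$.

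*Proof of (3.3).* We have $\mathcal L-L=\lambda R-3(W^2-Q^2)$. In the variable $y$, $\lambda R$ is the convolution with $\lambda^2K(\lambda\,\cdot)$. Hence $\|\lambda RP\|_{L^2}\lesssim\lambda^{3/2}$ and $\|\lambda RP\|_{L^\infty}\lesssim\lambda^2$. Finally, (3.1) gives $|(W^2-Q^2)P|\lesssim\beta\langle y\rangle^{-1}$.

Proposition 3.1 is proved. $\square$

## 4. Modulation close to the blowup profile

### 4.1. The bootstrap setting

From now on, time is defined by $t=\int_{\sigma_-}^\sigma\lambda$, so that $Y=\lambda\partial_t+\partial_x$. Set
$$F=\lambda^{-1}\mathcal P(U),\qquad\Phi=\partial_xE'(U),\qquad A=\mathcal M-3U^2 .$$
Then $\partial_tU=\Phi+F$. The Sobolev norms of $U$ and $\partial_tU$ are bounded by negative powers of $\lambda$, and $\lambda$ is increasing.

**Proposition 4.1.** *Let $k\ge3$, and let $N$ be large enough depending on $k$. There is $T>0$ such that, for every $t_*\in(0,T)$, the solution of (1.1) with $u(t_*)=U(t_*)$ exists on $[t_*,T]$ and satisfies*
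$$\|u(t)-U(t)\|_{H^k}\le\lambda^N(t).\tag{4.1}$$

The solution $u$ is in $H^\infty$ as long as (4.1) holds. We work on an interval $[t_*,t^*]\subset(0,T]$ where (4.1) holds, and we will improve this bound.

Constants do not depend on $N$ or $t_*$, while $T$ may be decreased depending on $N$. In particular, we assume that $\|F\|_{H^k}$ and $|E(U)-E(\Theta)-E_0|$ are at most $\lambda^{2N}$. We write $\tau=\lambda^{2N-C}$, where $C$ may increase from line to line.

### 4.2. Decomposition of the error

The error $v=u-U$ and the function $\Phi$ satisfy
$$\partial_tv=\partial_xAv-\partial_x(3Uv^2+v^3)-F,\qquad\partial_t\Phi=\partial_xA\Phi+\partial_xAF .\tag{4.2}$$
Define $s$ by $ds=dt/\lambda^2$, so that $\lambda_s/\lambda=\beta$ and $|\beta_s|\lesssim\beta^2$. Let
$$Z=-\partial_y\Gamma=-\lambda^{5/2}\Phi,\qquad w(s,y)=\lambda^{1/2}(v-\alpha\Phi)(t,\sigma+\lambda y).$$
We choose $\alpha(t)$ so that $(w,\psi)=0$. This is possible because $\psi'\in\mathcal Y_2$, so that by (3.2),
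$$(Z,\psi)=(\Gamma,\psi')=\|\Lambda Q\|_{L^2}^2+O(\beta).\tag{4.3}$$
Note that $|\alpha|\lesssim\|v\|_{L^2}$ and $\alpha(t_*)=0$. With $p=d\alpha/dt$, (4.2) becomes
$$w_s=\partial_y\mathcal Lw+\beta\Lambda w+pZ+\Psi,\tag{4.4}$$
where $\Psi=-\lambda^{5/2}\big(F+\partial_x(3Uv^2+v^3)+\alpha\partial_xAF\big)$. By (4.1), $\|\Psi\|_{H^1}\lesssim\tau$.

Write $w=b\Lambda Q+\varepsilon$ with $\varepsilon\perp\Lambda Q$. Then also $\varepsilon\perp\psi$. Set
$$q=(w,Q)=(\varepsilon,Q),\qquad\mathcal N^2=\|\varepsilon\|_{H^{1/2}}^2+\beta b^2 .$$
Since $\Lambda Q\in\mathcal Y_2$, we have
$$\|w\|_{H^{1/2}}\lesssim\beta^{-1/2}\mathcal N,\qquad\int\omega w^2\lesssim\mathcal N^2,\qquad|(f,w)|\lesssim\|f\|_*\mathcal N .\tag{4.5}$$
To control $b$, we use
$$J=(w,\rho_\beta),\qquad\rho_\beta(y)=\rho(y)\chi(-\beta y/\epsilon_0),$$
where the small constant $\epsilon_0>0$ is fixed in Section 5.1.

**Lemma 4.2.** *The following estimates hold:*
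$$|(w,\Gamma)|\lesssim\tau,\qquad|q|\lesssim\beta^{1/2}\mathcal N+\tau,\tag{4.6}$$
$$|p|\lesssim\beta^{-1/2}\mathcal N+\tau,\qquad p\|\Lambda Q\|_{L^2}^2=(w,L\psi')+O(\beta^{1/2}\mathcal N+\tau),\tag{4.7}$$
$$(\mathcal LZ,w)=-\beta\big(b\|\Lambda Q\|_{L^2}^2-\tfrac12q\big)+O(\beta^{3/2}\mathcal N+\tau),\tag{4.8}$$
$$|J_s|\lesssim\beta^{1/2}\mathcal N+\tau .\tag{4.9}$$

*Proof.* Conservation of energy gives $E(u)=E(U(t_*))=E(U)+O(\lambda^{2N})$. Expanding $E(U+v)$ and using (4.1), we get $|(E'(U),v)|\lesssim\tau$. Since $(E'(U),\Phi)=0$, this gives $|(w,\Gamma)|\lesssim\tau$. The bound on $q$ follows from $Q=\Xi-\Gamma$, (3.2) and (4.5).

Differentiating $(w,\psi)=0$ gives
$$p(Z,\psi)=(w,\mathcal L\psi')+\beta(w,\Lambda\psi)+O(\tau).$$
Since $\Lambda\psi\in\mathcal Y_1$, estimate (4.7) follows from (4.3), (3.3) and (4.5).

Next, $\partial_tE'(U)=A(\Phi+F)$, so $(1+\lambda A)\Phi=YE'(U)-\lambda AF$. After rescaling, and using $\lambda YQ(y)=-\beta yQ'$, this reads
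$$\mathcal LZ=-\beta yQ'-\lambda Y\Xi+\tfrac32\beta\Gamma+\lambda^{7/2}AF .$$
Now (4.8) follows from (3.2), (4.5), (4.6) and $yQ'=\Lambda Q-\frac12Q$.

Finally, write $\partial_y\rho_\beta=-\Lambda Q+\rho_1$. Then $\|\rho_1\|_{H^1}\lesssim\beta^{1/2}$ and $\|\rho_1\|_{W^{2,\infty}}\lesssim\beta$. By (2.5) and $|\beta_s|\lesssim\beta^2$,
$$\|\mathcal L\rho_1\|_*+\beta\|\Lambda\rho_\beta\|_*+\|\partial_s\rho_\beta\|_*\lesssim\beta^{1/2}.$$
Also, $(Z,\rho_\beta)=(-Q+\Xi,-\Lambda Q+\rho_1)=O(\beta)$, by $(Q,\Lambda Q)=0$ and (3.2). From (4.4),
$$J_s=(w,\mathcal L\Lambda Q)+(w,-\mathcal L\rho_1-\beta\Lambda\rho_\beta+\partial_s\rho_\beta)+p(Z,\rho_\beta)+O(\tau).$$
By (3.3), the first term equals $-q+O(\beta^{1/2}\mathcal N)$. Estimates (4.5)–(4.7) then give (4.9). $\square$

## 5. Energy estimates

### 5.1. Estimate in the energy space

Let
$$\mathcal F_0=(\mathcal Lw,w),\qquad\mathcal F=\mathcal F_0+K_0\beta J^2 .$$

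**Proposition 5.1.** *For suitable $\epsilon_0$ and $K_0$,*
$$\mathcal N^2\le C(\mathcal F+\tau^2),\qquad\frac{d\mathcal F}{ds}\le\beta\mathcal F+C\beta(\mathcal N^2+\tau^2).$$

*Proof.* *Coercivity.* We have $(Lw,w)=(L\varepsilon,\varepsilon)-2bq$ and $R\ge0$. By (3.1), $|W^2-Q^2|\lesssim\beta+\lambda^{1/2}\omega$. Hence (1.4), (4.5), (4.6) and Young's inequality give, for small $t$,
$$\mathcal F_0\ge\frac{c_0}2\|\varepsilon\|_{H^{1/2}}^2-C_0\beta b^2-\tau^2,$$
where $C_0$ does not depend on $\epsilon_0$.

Now $J=b(\Lambda Q,\rho_\beta)+(\varepsilon,\rho_\beta)$. Here $(\Lambda Q,\rho_\beta)\to m_0^2/8$ and $\beta\|\rho_\beta\|_{L^2}^2\le C(\epsilon_0+\beta)$. Therefore $\beta J^2\lesssim\mathcal N^2$, and
$$\beta b^2\le C\beta J^2+C(\epsilon_0+\beta)\|\varepsilon\|_{L^2}^2$$
with $C$ independent of $\epsilon_0$. The first estimate follows by taking $\epsilon_0$ small and $K_0$ large.

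*Time derivative.* In the original variables, $\mathcal F_0=((1+\lambda A)\tilde v,\tilde v)$ with $\tilde v=v-\alpha\Phi$. We differentiate using (4.2) and the identities
$$(A\tilde v,\partial_xA\tilde v)=0,\qquad2(\tilde v,\partial_xA\tilde v)=-3\int\partial_x(U^2)\tilde v^2 .$$
This gives
$$\frac{d\mathcal F_0}{ds}=\beta(\mathcal F_0-\|w\|_{L^2}^2)+3\int\big(\beta W^2-\lambda Y(W^2)\big)w^2+2p(\mathcal LZ,w)+2(\mathcal Lw,\Psi).$$
Let $B=-1+3Q^2+3y(Q^2)'$. By (3.1) and (4.5), the first two terms equal
$$\beta\mathcal F_0+\beta(Bw,w)+O(\beta\mathcal N^2).$$
By (4.6)–(4.8), $|pq|\lesssim\mathcal N^2+\tau^2$ and
$$2p(\mathcal LZ,w)=-2\beta b\,(w,L\psi')+O\big(\beta(\mathcal N^2+\tau^2)\big).$$
The term containing $\Psi$ is also $O(\beta(\mathcal N^2+\tau^2))$. Thus
$$\frac{d\mathcal F_0}{ds}=\beta\mathcal F_0+\beta\big[(Bw,w)-2b(w,L\psi')\big]+O\big(\beta(\mathcal N^2+\tau^2)\big).\tag{5.1}$$

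Neither term in the bracket is bounded by $\mathcal N^2$, but their large parts cancel. To see this, apply the identity $L(yf')=y(Lf)'+Lf+Bf$ to $f=\Lambda Q$. Since $\psi'=\Lambda Q+y(\Lambda Q)'$, we find
$$B\Lambda Q=L\psi'+\Lambda Q+\tfrac32Q .$$
Because $(L\psi',\Lambda Q)=(\psi,Q')=\|\Lambda Q\|_{L^2}^2$, it follows that $(B\Lambda Q,\Lambda Q)=2\|\Lambda Q\|_{L^2}^2$. Therefore
$$(Bw,w)=(B\varepsilon,\varepsilon)+2b(B\Lambda Q,w)-b^2(B\Lambda Q,\Lambda Q)=(B\varepsilon,\varepsilon)+2b(w,L\psi')+3bq .$$
The bracket in (5.1) equals $(B\varepsilon,\varepsilon)+3bq$, which is $O(\mathcal N^2+\tau^2)$ by (4.6).

Lastly, (4.9), $|\beta_s|\lesssim\beta^2$ and $\beta J^2\lesssim\mathcal N^2$ give $|(\beta J^2)_s|\lesssim\beta(\mathcal N^2+\tau^2)$. Since $\mathcal F_0\le\mathcal F$, the second estimate follows. $\square$

Proposition 5.1 yields
$$\mathcal F_s\le C_1\beta\mathcal F+C\beta\tau^2,$$
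with $C_1$ independent of $N$. We have $\beta\,ds=d\lambda/\lambda$ and $\mathcal F(t_*)=0$. For $N$ large, integrating the derivative of $\lambda^{-C_1}\mathcal F$ gives $\mathcal F\lesssim\tau^2$. Hence $\mathcal N\lesssim\tau$.

By (4.7) and $\alpha(t_*)=0$, we then have $|\alpha|\lesssim\tau$. We conclude that
$$\|v\|_{L^2}\lesssim\lambda^{2N-C}.\tag{5.2}$$

### 5.2. Estimate of the higher derivatives

Let $a=3U^2$, $g=\partial_x^{k-1}v$, and
$$\mathcal E=\|g_x\|_{L^2}^2-\big(k+\tfrac12\big)(ag,Dg).$$
We write $\simeq$ for equality up to terms bounded by
$$\lambda^{-C}\|v\|_{H^k}\big(\|v\|_{H^{k-1}}+\|v\|_{H^k}^2+\|F\|_{H^k}\big).$$
Interpolation between (4.1) and (5.2) gives $\|v\|_{H^{k-1}}\lesssim\lambda^{N+N/k-C}$. So all such terms are $O(\lambda^{2N+N/k-C})$.

Let $\mathcal H$ be the Hilbert transform, with $D=\mathcal H\partial_x$. If $\xi$ and $\xi'$ have opposite signs, then $|\xi'|\le|\xi-\xi'|$. By Plancherel's theorem and Young's inequality,
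$$\|[\mathcal H,f]g_x\|_{L^2}+\|[D,f]g\|_{L^2}\lesssim\|f\|_{H^2}\|g\|_{L^2}.\tag{5.3}$$

Since $\partial_x\mathcal M$ is skew-adjoint, the usual energy estimate for (4.2) gives
$$\frac d{dt}\|g_x\|_{L^2}^2\simeq-(2k+1)\int a_xg_x^2 .$$
The operator $\partial_xR$ is bounded on $L^2$, so
$$\frac d{dt}(ag,Dg)\simeq\big(\partial_xDg-ag_x,\ (aD+Da)g\big).$$
We estimate the three contributions, using (5.3) and $D^2=-\partial_x^2$:
$$(ag_x,(aD+Da)g)\simeq2(a^2g_x,\mathcal Hg_x)=([a^2,\mathcal H]g_x,g_x)\simeq0,$$
$$(\partial_xDg,aDg)=-\frac12\int a_x(\mathcal Hg_x)^2\simeq-\frac12\int a_xg_x^2,$$
$$(\partial_xDg,D(ag))=-(g_{xxx},ag)\simeq-\frac32\int a_xg_x^2 .$$
Therefore $\frac d{dt}(ag,Dg)\simeq-2\int a_xg_x^2$, and so $d\mathcal E/dt\simeq0$.

We also have $\mathcal E\simeq\|v\|_{H^k}^2$ and $\mathcal E(t_*)=0$. Integrating in time gives
$$\|v\|_{H^k}^2\lesssim\lambda^{2N+N/k-C}.$$
For $N>kC$ and $T$ small, this strictly improves (4.1). Proposition 4.1 follows by continuity. $\square$

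## 6. Proof of the main results

Let $t_n\downarrow0$, and let $u_n$ be the solution of (1.1) with $u_n(t_n)=U(t_n)$. Let $T_0$ be the time given by Proposition 4.1 for $k=3$.

On every compact subinterval of $(0,T_0]$, and for $n$ large, $u_n$ is bounded in $H^3$ and $\partial_tu_n$ is bounded in $H^1$. A subsequence therefore converges weakly in $H^3$ at each time, and locally uniformly in $(t,x)$. The limit $u$ solves (1.1) and belongs to $C((0,T_0],H^2)$.

For every $k$ and every large $N$, the bound (4.1) passes to the limit near $t=0$. By persistence of regularity, $u\in C((0,T_0],H^\infty)$. Moreover,
$$\|u(t)-U(t)\|_{H^k}\lesssim\lambda^N(t)\quad\text{for all }k,N .\tag{6.1}$$

The function $f=U-Q_\lambda-\Theta$ belongs to $\mathcal A^{1/2-\kappa}$. By Lemma 2.1,
$$\|f\|_{H^{1/2}}^2\lesssim\|f\|_{L^\infty}\big(\|f\|_{L^1}+\|Df\|_{L^1}\big)\lesssim h^{1-2\kappa-\eta}\to0 .$$
Together with (6.1), this proves (1.3).

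Since $(Q_\lambda,\Theta)\to0$, conservation of mass gives $\|u\|_{L^2}^2=\|Q\|_{L^2}^2+\|\Theta\|_{L^2}^2$. Conservation of energy, (6.1) and Proposition 3.1(ii) give $E(u)=E(\Theta)+E_0$.

It remains to express the parameters in terms of $t$. As $\lambda\sim h$, the time $t=\int_{\sigma_-}^\sigma\lambda$ is equivalent to the reference time $\int_{\sigma_-}^\sigma h$ of Section 2.1.

In the setting of Theorem 1.1, this gives $\lambda(t)\sim8E_0t/m_0^2$. There $h$ is a multiple of $e^{8E_0\sigma/m_0^2}$, which gives the asymptotics of $\sigma(t)$.

In the setting of Theorem 1.3, it gives $\lambda(t)\sim t^\nu|\log t|^\gamma$ and $\sigma(t)\to\sigma_-$. The mass is $m$ by the choice of $\Theta$.

Theorems 1.1 and 1.3 are proved, and Corollary 1.2 follows from Theorem 1.1 and (1.2). $\square$
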